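\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Semisimplicity of Hecke operators on the cohomology of congruence groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof.$\:\:$}}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\gaaa}{{\mathfrak g}}
\newcommand{\haaa}{{\mathfrak h}}
\newcommand{\kaaa}{{\mathfrak k}}
\newcommand{\aaaa}{{\mathfrak a}}
\newcommand{\maaa}{{\mathfrak m}}
\newcommand{\naaa}{{\mathfrak n}}
\newcommand{\paaa}{{\mathfrak p}}
\newcommand{\qaaa}{{\mathfrak q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
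\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\gK}{{(\gaaa,K_\infty)}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive algebraic group over $\Q$ with complexified Lie algebra $\gaaa$. Fix an open subgroup $K_\infty$ of a maximal compact subgroup of $G(\R)$. Let $A_G$ be the identity component of the group of real points of the maximal $\Q$-split central torus. A neat compact open subgroup $K\subset G(\A_f)$ determines the manifold
$$Y:=G(\Q)\backslash G(\A)/A_GK_\infty K\ ,$$
a finite union of quotients of a symmetric space by congruence groups $\Gamma$. Let $\partial Y$ be the boundary of its Borel--Serre compactification $\bar Y$. Every finite-dimensional algebraic representation $E$ of $G_\C$ defines a local system on $\bar Y$.

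Let $\T$ be the tensor product, over all primes $p$, of the Bernstein centers of the groups $G(\Q_p)$. This commutative algebra acts on the $K$-fixed vectors of any smooth representation of $G(\A_f)$, and hence on the cohomology of $Y$. Its image contains all the classical Hecke operators at the primes where $K$ is hyperspecial.

For compact $Y$, Hodge theory provides a basis of $H^*(Y,E)$ consisting of Hecke eigenclasses. For non-compact $Y$, harmonic forms must be replaced by automorphic forms which are only \emph{generalized} eigenvectors of the center $\cZ$ of $\cU(\gaaa)$. In real rank one, Bunke and Olbrich \cite{BO} analyzed these generalized eigenspaces and used them to compute the cohomology of $\Gamma$ even with infinite-dimensional coefficients. For finite-dimensional coefficients and arbitrary rank, the reduction to automorphic forms is Franke's theorem \cite{Fr}. On the spaces which arise, the Hecke operators have Jordan blocks of unbounded size, coming from derivatives of Eisenstein series. We prove that none of these blocks survives in $H^*(Y,E)$.

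\begin{theorem}\label{main}
For all $G,K,E$ and all $i\ge 0$, each of the spaces
$$H^i(Y,E)\ ,\qquad H^i_c(Y,E)\ ,\qquad H^i(\partial Y,E)$$
has a basis of simultaneous eigenvectors of $\T$. Moreover, the de Rham complex $\Omega^*(Y,E)$ is isomorphic to $\bigoplus_i H^i(Y,E)[-i]$ in the derived category of $\T$-modules.
\end{theorem}

For the cuspidal and the inner cohomology, semisimplicity is a classical consequence of the Petersson product. For $GL(2)$ it can be read off from the work of Harder \cite{Ha}. If $E$ has regular highest weight, then for $H^*(Y,E)$ it follows from the construction of all classes by values of Eisenstein series (\cite{Fr}, \cite{LS}). For general $E$, and in particular for $E=\C$, the decomposition of Franke--Schwermer \cite{FS} yields only generalized eigenspaces. Franke's filtration describes subquotients of these but not their extensions. Where semisimplicity is needed, one therefore usually localizes first so that only cusp forms remain; see \cite{IM} for a recent instance. We have not found the general statement in the literature. Note that it cannot be extended to the whole of $G(\A_f)$, whose action is not semisimple even for modular curves.

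The Manin--Drinfeld principle splits off the Eisenstein cohomology when its Hecke eigenvalues differ from those of the inner cohomology. Theorem \ref{main} gives a splitting without this hypothesis.

\begin{kor}\label{md}
Let $E$ be defined over $\Q$, and take rational cohomology. The Hecke operators at the primes where $K$ is hyperspecial generate a finite product of number fields in the endomorphism ring of
$$H^*_c(Y,E)\oplus H^*(Y,E)\oplus H^*(\partial Y,E)\ .$$
In particular, the restriction $H^i(Y,E)\to H^i(\partial Y,E)$ has a rational Hecke-equivariant section on its image. These operators also act semisimply on $H^*(Y,\F_\ell)$ for all but finitely many primes $\ell$.
\end{kor}

Theorem \ref{main} comes from a result about the infinite-dimensional coefficients considered in \cite{BO}. Let $\cA$ be the space of automorphic forms on $G(\Q)\backslash G(\A)$. Let $\haaa\subset\gaaa$ be a Cartan subalgebra with Weyl group $W$. For $\Lambda\in\haaa^*$ let $d(\Lambda)$ be the number of positive roots orthogonal to $\Lambda$.

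\begin{theorem}\label{ext}
Let $V$ be a finitely generated $\gK$-module with infinitesimal character $\Lambda$. Then $\Ext^i_{\gK}(V,\cA)$ is a direct sum of generalized eigenspaces of $\T$. On each of them the $(d(\Lambda)+1)$-st power of the corresponding maximal ideal acts by zero. In particular, $\T$ acts semisimply if $\Lambda$ is regular.

For $G=GL(n)$ this bound is attained for every $\Lambda$.
\end{theorem}

In Section \ref{appl} we apply this to the coherent cohomology of Shimura varieties, where we obtain semisimplicity in all regular weights. We also apply it to the groups $H^i(\Gamma,V_{-\infty})$ of \cite{BO} in real rank one. The last assertion is proved in Section \ref{gln}.

The idea of the proof is as follows. Near a fixed cuspidal support, both $\T$ and $\cZ$ act through functions of the Eisenstein parameter. If $\Lambda$ is regular, then the functions coming from $\cZ$ contain a system of local coordinates. Every Hecke operator therefore coincides with a power series in invariant differential operators, and these act on cohomology by scalars. The operators defined by invariant functions of the Eisenstein parameter go back to Langlands (\cite{MW}, III.2). Playing Hecke operators against archimedean operators on Eisenstein series is an idea of Lindenstrauss--Venkatesh \cite{LV}, who used it to construct cusp forms. The deep inputs are two theorems of Franke, recalled as (C) and (D) below.

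Two questions are not settled here. For coherent cohomology in singular weights we obtain only the bound of Theorem \ref{ext}. In higher rank and positive degree we work with $\Ext^i_{\gK}(V,\cA)$ and do not compare it with the cohomology of $\Gamma$ in distribution vectors.

\section{Multipliers on automorphic forms}\label{mult}

Fix a minimal parabolic $\Q$-subgroup of $G$, a Levi factor $M_0$ of it, and a maximal compact subgroup of $G(\A)$ in good position. Since maximal compact subgroups of $G(\R)$ are conjugate, we may assume that it contains $K_\infty$. We take $\haaa$ in the complexified Lie algebra of $M_0$. From now on all parabolic subgroups $P=MN$ and their Levi factors are standard. We regard $\aaaa_M^*:=X^*(M)\otimes\C$ as a subspace of $\haaa^*$, and $H_P:G(\A)\to\aaaa_M$ is the usual height function.

For a parabolic subgroup $Q$ let $\cA_Q$ be the space of automorphic forms on $N_Q(\A)M_Q(\Q)\backslash G(\A)$. No central character is imposed. Thus $\cA_G=\cA$, and for $Q'\subset Q$ we have the constant term map $\cA_Q\to\cA_{Q'}$. A map is called equivariant if it commutes with $\gK$ and with $G(\A_f)$.

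A \emph{cuspidal datum} is a pair $(P,\pi)$, where $\pi$ is the class of an irreducible, not necessarily unitary, cuspidal automorphic representation of $M(\A)$. Let $I(\pi)\subset\cA_P$ be the representation obtained by normalized induction from the $\pi$-isotypic cusp forms. For $\phi\in I(\pi)$ and $\lambda\in\aaaa_M^*$ put $\phi_\lambda:=e^{\langle\lambda,H_P\rangle}\phi$.

Let $W(M,M')$ be the finite set of classes modulo $M(\Q)$ of elements $w\in G(\Q)$ with $wMw^{-1}=M'$. Let $W^Q(M,M')$ be the subset represented in $M_Q(\Q)$. The data $(P,\pi)$ and $(P',w\pi)$, $w\in W(M,M')$, are called associate. A \emph{cuspidal support} $\xi$ is a class of associate data; it is a finite set.

Let $\cO_M$ be the ring of formal power series at $0\in\aaaa_M^*$. Let $\cD_M$ be its continuous dual, the space of functionals $u\mapsto (h(\partial_\lambda)u)(0)$ with $h$ a polynomial. It is an $\cO_M$-module by $(aD)(u):=D(au)$. Since $\cO_M$ is a domain, multiplication by any $a\ne0$ is surjective on $\cD_M$. The map $D\otimes\phi\mapsto D(\phi_\lambda)$ identifies $\cD_M\otimes I(\pi)$ with the space
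$$J(\pi):={\rm span}\{h(H_P)\phi\:|\:h\mbox{ a polynomial},\ \phi\in I(\pi)\}\subset\cA_P\ .$$
This makes $J(\pi)$ an $\cO_M$-module. The action is equivariant, since linear functions of $\lambda$ act, up to additive constants, as derivatives of left translations by $A_M$.

We use the following three known facts.

\begin{itemize}
\item[(A)] (\cite{MW}, I.3.2--I.3.7.) The cuspidal components of the constant terms define an injective equivariant map
$$\kappa_Q:\cA_Q\longrightarrow\bigoplus_{(P,\pi),\ P\subset Q}J(\pi)\ .$$
Taking the constant term along $Q'\subset Q$ corresponds to dropping the summands with $P\not\subset Q'$.

\item[(B)] (\cite{MW}, II.1.7, IV.1.8.) For $P\subset Q$ and $\phi\in I(\pi)$, the Eisenstein series
$$\cE^Q(\phi,\lambda)(g)=\sum_{\gamma\in P(\Q)\backslash Q(\Q)}\phi_\lambda(\gamma g)$$
is meromorphic in $\lambda$. So are the intertwining operators $C(w,\lambda)\phi$, which take values in finite-dimensional subspaces of $I(w\pi)$. Let $q\neq0$ be a holomorphic germ at $0$ which clears all their denominators. Then for $D\in\cD_M$ the function $D(q\,\cE^Q(\phi,\cdot))$ belongs to $\cA_Q$, and
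\begin{equation}\label{ct}
\kappa_Q\big(D(q\,\cE^Q(\phi,\cdot))\big)=\sum_{P'\subset Q}\ \sum_{w\in W^Q(M,M')}D\Big(q(\lambda)\,\big(C(w,\lambda)\phi\big)_{w\lambda}\Big)\ .
\end{equation}

\item[(C)] (\cite{Fr}, Thm.~14 and Cor.~1; compare \cite{FS}, 1.3--1.4.) The functions $D(q\,\cE^Q(\phi,\cdot))$ span $\cA_Q$.
\end{itemize}

Franke states (C) for $Q=G$ and forms invariant under $A_G$. Polynomials on $A_G$ are supplied by the derivatives in the directions $\aaaa_G^*$. The case of general $Q$ follows by parabolic induction from the case of the group $M_Q$. The span does not depend on the choice of $q$, since $\cD_M$ is divisible.

For a cuspidal support $\xi$ we define the ring of \emph{multipliers}
$$\cO_\xi:=\Big\{(a_\pi)\in\prod_{(P,\pi)\in\xi}\cO_M\ \Big|\ a_{w\pi}(w\lambda)=a_\pi(\lambda)\ \ \forall w\Big\}\ .$$
For any $(P,\pi)\in\xi$ the projection $a\mapsto a_\pi$ identifies $\cO_\xi$ with the ring of invariants $\cO_M^{W_\pi}$, where $W_\pi\subset W(M,M)$ is the stabilizer of $\pi$. Let $\cA_{Q,\xi}$ be the preimage under $\kappa_Q$ of the sum of the $J(\pi)$ with $(P,\pi)\in\xi$.

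\begin{theorem}\label{dec}
We have $\cA_Q=\bigoplus_\xi\cA_{Q,\xi}$. Each $\cA_{Q,\xi}$ carries an equivariant action of $\cO_\xi$, and the constant term maps $\cA_{Q,\xi}\to\cA_{Q',\xi}$ are $\cO_\xi$-linear. There is a homomorphism
$$\epsilon:\cZ\otimes\T\longrightarrow\cO_\xi\ ,$$
independent of $Q$, through which $\cZ$ and $\T$ act on $\cA_{Q,\xi}$.
\end{theorem}

\proof
By (\ref{ct}), a function $f=D(q\,\cE^Q(\phi,\cdot))$ built from $(P,\pi)\in\xi$ lies in $\cA_{Q,\xi}$. By (C) the spaces $\cA_{Q,\xi}$ therefore span $\cA_Q$, and by (A) their sum is direct. It follows that $\cA_{Q,\xi}$ is spanned by the functions $f$ built from data in $\xi$.

Let $a\in\cO_\xi$ act on each $J(\pi')$, $(P',\pi')\in\xi$, by $a_{\pi'}$. On the term of (\ref{ct}) indexed by $w$, this inserts the factor $a_{w\pi}(w\lambda)=a_\pi(\lambda)$ under $D$. The factor does not depend on $w$. Hence
\begin{equation}\label{act}
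a\cdot\kappa_Q(f)=\kappa_Q\big((a_\pi D)(q\,\cE^Q(\phi,\cdot))\big)\ .
\end{equation}
Thus $\kappa_Q(\cA_{Q,\xi})$ is stable under $\cO_\xi$. We transport the action to $\cA_{Q,\xi}$ by the injective map $\kappa_Q$. It is equivariant, and by the second part of (A) it commutes with constant terms.

It remains to construct $\epsilon$. Let $\gamma:\cZ\to\C[\haaa^*]^W$ be the Harish-Chandra isomorphism, and let $\Lambda_\pi\in\haaa^*$ represent the infinitesimal character of $\pi_\infty$. For $z\in\cZ$ we have $z\phi_\lambda=\epsilon_\pi(z)(\lambda)\phi_\lambda$ with
\begin{equation}\label{hc}
\epsilon_\pi(z)(\lambda):=\gamma(z)(\Lambda_\pi+\lambda)\ .
\end{equation}
Now let $t$ belong to the Bernstein center of $G(\Q_p)$. By \cite{Be}, it acts on the representation induced from $\pi_p\otimes e^{\langle\lambda,H_P\rangle}$ by a scalar $\epsilon_\pi(t)(\lambda)$. This scalar is holomorphic in $\lambda$ and depends only on the supercuspidal support.

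Conjugation by $w$ changes neither the infinitesimal character nor the supercuspidal support of an induced representation. Hence $\epsilon(r):=(\epsilon_\pi(r))$ belongs to $\cO_\xi$ for $r=z,t$.

Both $z$ and $t$ commute with derivatives in $\lambda$. Indeed, $z$ is a differential operator on $G(\R)$. All the $\phi_\lambda$ are fixed by one compact open subgroup of $G(\Q_p)$, so $t$ acts on them as one finite linear combination of right translations. Therefore
$$r\,D(\phi_\lambda)=D\big(\epsilon_\pi(r)(\lambda)\phi_\lambda\big)\ ,$$
that is, $r$ acts on $J(\pi)$ by $\epsilon_\pi(r)$. Since $\kappa_Q$ is injective and equivariant, $r$ acts on $\cA_{Q,\xi}$ by $\epsilon(r)$.
\hB

\section{The Hecke action on $\Ext$}\label{hecke}

By a \emph{complex of constant terms} we mean a bounded complex $\cB^\bullet$ whose terms are finite direct sums of spaces $\cA_Q$ and whose differentials have multiples of constant term maps as matrix entries. The simplest example is $\cA$ placed in degree zero. By Theorem \ref{dec} we have $\cB^\bullet=\bigoplus_\xi\cB^\bullet_\xi$, and $\cB^\bullet_\xi$ is a complex of $\cO_\xi$-modules.

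Let $V$ be a finitely generated $\gK$-module with infinitesimal character $\Lambda$. Let $\maaa\subset\cZ$ be the ideal of all $z$ with $\gamma(z)(\Lambda)=0$. Since $\cU(\gaaa)$ is Noetherian, $V$ has a resolution $F_\bullet$ by finitely generated projective $\gK$-modules. The groups $\Ext^i_{\gK}(V,\cB^\bullet)$ are the cohomology of the total complex $\Hom_{\gK}(F_\bullet,\cB^\bullet)$. In particular they commute with direct sums in the second argument.

The stabilizer $W_\Lambda\subset W$ is generated by the reflections in the roots orthogonal to $\Lambda$. Its coinvariant algebra $C_\Lambda$ is the quotient of $\C[\haaa^*]$ by the ideal generated by the $W_\Lambda$-invariants which vanish at $\Lambda$. It is a local graded algebra with top degree $d(\Lambda)$ (\cite{Hu}, Ch.~3).

\begin{theorem}\label{gen}
Let $\cB^\bullet$ be a complex of constant terms.
\begin{enumerate}
\item If $\Ext^i_{\gK}(V,\cB_\xi^\bullet)\neq0$, then $\T$ acts on it through a subalgebra of a quotient of $C_\Lambda$.
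\item If $\Lambda$ is regular, then for every $K$ the complex $\Hom_{\gK}(F_\bullet,\cB^\bullet)^K$ is isomorphic, in the derived category of $\T$-modules, to a direct sum of shifts of one-dimensional modules.
\end{enumerate}
\end{theorem}

\proof
We start with Wigner's lemma (compare \cite{BW}, I.4) in the form which we need.

\begin{lem}\label{wig}
The $\cO_\xi$-module $\Ext^i_{\gK}(V,\cB_\xi^\bullet)$ is annihilated by $\epsilon(\maaa)\cO_\xi$.
\end{lem}
\proof
Since $G$ is connected, $K_\infty$ acts trivially on $\cZ$. Thus $z\in\maaa$ is an endomorphism of every $\gK$-module, and it commutes with all homomorphisms. Its actions on $\Hom_{\gK}(F_\bullet,\cB^\bullet_\xi)$ through the first and through the second argument agree. On $F_\bullet$ it lifts the zero endomorphism of $V$, so it is homotopic to zero. On $\cB^\bullet_\xi$ it acts by $\epsilon(z)$.
\hB

\begin{lem}\label{coinv}
Let $(P,\pi)\in\xi$. If $\Lambda_\pi\notin W\Lambda$, then $\epsilon(\maaa)\cO_\xi=\cO_\xi$. Otherwise $\cO_M/\epsilon_\pi(\maaa)\cO_M$ is a quotient of $C_\Lambda$, and it contains $\cO_\xi/\epsilon(\maaa)\cO_\xi$ as a subalgebra.
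\end{lem}
\proof
If $\Lambda_\pi\notin W\Lambda$, then some $z\in\maaa$ has $\gamma(z)(\Lambda_\pi)\ne0$. By (\ref{hc}) the multiplier $\epsilon(z)$ is then a unit.

In the other case we may assume that $\Lambda=\Lambda_\pi$. Let $\hat S$ be the completion of $\C[\haaa^*]$ at $\Lambda$. Restriction to the affine subspace $\Lambda+\aaaa_M^*$ is a surjection $\hat S\to\cO_M$. By (\ref{hc}) it maps $\gamma(z)$ to $\epsilon_\pi(z)$. We claim that $\hat S/\gamma(\maaa)\hat S=C_\Lambda$.

Let $u$ be a $W_\Lambda$-invariant polynomial with $u(\Lambda)=0$, and let $k\ge1$. Choose a polynomial $v$ which agrees with $u$ to order $k$ at $\Lambda$ and vanishes to order $k$ at the other points of $W\Lambda$. Then $|W_\Lambda|^{-1}\sum_{w\in W}wv$ belongs to $\gamma(\maaa)$ and agrees with $u$ to order $k$ at $\Lambda$. Ideals of $\hat S$ are closed, so $u\in\gamma(\maaa)\hat S$. Conversely, every element of $\gamma(\maaa)$ is such a polynomial $u$. This proves the claim.

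Finally, suppose that $a\in\cO_M^{W_\pi}$ equals $\sum_j\epsilon_\pi(z_j)b_j$ with $z_j\in\maaa$ and $b_j\in\cO_M$. The $\epsilon_\pi(z_j)$ are $W_\pi$-invariant. Averaging over $W_\pi$, we may take $b_j\in\cO_M^{W_\pi}$. Hence $\cO_\xi/\epsilon(\maaa)\cO_\xi\to\cO_M/\epsilon_\pi(\maaa)\cO_M$ is injective.
\hB

Since $\T$ acts through $\epsilon$, the two lemmas prove the first assertion.

Now let $\Lambda$ be regular, so that $C_\Lambda=\C$. We treat each $\xi$ separately. If $\Lambda_\pi\notin W\Lambda$, then the two lemmas show that $\xi$ contributes an exact complex.

Otherwise let $\hat\cZ$ be the $\maaa$-adic completion of $\cZ$. By Lemma \ref{coinv}, $\epsilon_\pi(\maaa)$ generates the maximal ideal of $\cO_M$. Therefore $\epsilon_\pi$ extends to a surjection $\hat\cZ\to\cO_M$. In particular $\cO_\xi=\cO_M$. Since $\cO_M$ is a power series ring, the surjection has a section $\sigma$ which is a homomorphism of algebras. Thus $\T$ acts on $\cB^\bullet_\xi$ through
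$$\sigma\circ\epsilon:\T\longrightarrow\hat\cZ\ .$$

Consider the category of $\gK$-modules with a commuting action of $\hat\cZ$ which extends that of $\cZ$. It is a Grothendieck category, so it has enough injectives. The forgetful functor to $\gK$-modules has the exact left adjoint $\hat\cZ\otimes_\cZ(\cdot)$, and hence it preserves injectives. Choose an injective resolution $(\cB^\bullet_\xi)^K\to\cI^\bullet$ in this category. We obtain $\hat\cZ$-linear quasi-isomorphisms
$$\Hom_{\gK}(F_\bullet,(\cB^\bullet_\xi)^K)\longrightarrow\Hom_{\gK}(F_\bullet,\cI^\bullet)\longleftarrow\Hom_{\gK}(V,\cI^\bullet)\ .$$
We regard them as $\T$-linear by means of $\sigma\circ\epsilon$. The complex on the right is annihilated by $\maaa\hat\cZ$, so $\T$ acts on it through a character. Being a complex of vector spaces, it is quasi-isomorphic to its cohomology. Summing over $\xi$ proves the second assertion.
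\hB

A subalgebra of a quotient of $C_\Lambda$ is local, and the $(d(\Lambda)+1)$-st power of its maximal ideal vanishes. The case $\cB^\bullet=\cA$ of Theorem \ref{gen} therefore gives the bound in Theorem \ref{ext}.

\section{The Borel--Serre boundary}\label{bs}

In this section we express the three cohomology groups of Theorem \ref{main} by complexes of constant terms. Let $\tilde E$ be the dual of $E$. The standard complex $C^*(\gaaa,K_\infty;U\otimes E)$ of a $\gK$-module $U$ equals $\Hom_{\gK}(F_\bullet,U)$, where $F_\bullet$ is the Koszul resolution of $\tilde E$. We need the second theorem of Franke.

\begin{itemize}
\item[(D)] (\cite{Fr}, Thm.~18.) The inclusion of $\cA$ into the space of smooth functions on $G(\Q)\backslash G(\A)$ induces a quasi-isomorphism of the complexes $C^*(\gaaa,K_\infty;\,\cdot\otimes E)$.
\end{itemize}

Franke fixes the character of $A_G$, and he uses only the forms annihilated by a power of the annihilator of $\tilde E$ in $\cZ$. The other generalized eigenspaces of $\cZ$ do not contribute, by Wigner's lemma. The factor $A_G$ is added by the Poincar\'e lemma, which holds both for smooth functions and for exponential polynomials on $A_G$.

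Number the maximal proper parabolic subgroups. Let $\cB^k$, $k\ge0$, be the direct sum of the $\cA_Q$, where $Q$ runs through the intersections of $k$ of them. Thus $\cB^0=\cA$. With the alternating sums of the constant term maps as differentials, $\cB^\bullet$ is a complex of constant terms. So is $\cB_\partial^\bullet$, defined by $\cB_\partial^k:=\cB^{k+1}$ for $k\ge0$.

\begin{prop}\label{model}
There are isomorphisms of $\T$-modules
\begin{eqnarray*}
H^i(Y,E)&\cong&\Ext^i_{\gK}(\tilde E,\cA)^K\ ,\\
H^i_c(Y,E)&\cong&\Ext^i_{\gK}(\tilde E,\cB^\bullet)^K\ ,\\
H^i(\partial Y,E)&\cong&\Ext^i_{\gK}(\tilde E,\cB_\partial^\bullet)^K\ .
\end{eqnarray*}
The first is induced by $\T$-linear quasi-isomorphisms which connect $\Omega^*(Y,E)$ with $C^*(\gaaa,K_\infty;\cA^K\otimes E)$.
\end{prop}

\proof
Let $X:=G(\R)/A_GK_\infty$. Let $\bar X$ be its Borel--Serre bordification and $\overline{e(Q)}\subset\bar X$ the closed face of $Q$, with $\overline{e(G)}=\bar X$ (see \cite{BS}). The spaces
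$$\bar Y_Q:=Q(\Q)\backslash\big(\overline{e(Q)}\times G(\A_f)/K\big)$$
are closed faces of $\bar Y$, and $\bar Y_Q\cap\bar Y_{Q'}=\bar Y_{Q\cap Q'}$. The faces of the maximal proper parabolic subgroups cover $\partial Y$. Hence $H^*(\partial Y,E)$ is computed by the Mayer--Vietoris double complex of the $\bar Y_Q$, $Q\ne G$. The groups $H^*_c(Y,E)=H^*(\bar Y,\partial Y;E)$ are computed by the augmented double complex, which includes $Q=G$.

We now replace the cochains of $\bar Y_Q$ in three steps by quasi-isomorphic complexes. Each step is natural with respect to inclusions $Q'\subset Q$.

First, the maps
$$\overline{e(Q)}\longrightarrow\bar X\longleftarrow X\longleftarrow G(\R)/K_\infty$$
are $Q(\Q)$-equivariant and are homotopy equivalences. After taking the product with $G(\A_f)/K$, the group $Q(\Q)$ acts freely and properly on all four spaces. We may therefore replace $\bar Y_Q$ by $Q(\Q)\backslash G(\A)/K_\infty K$. The inclusions of faces become covering maps. The de Rham complex of this manifold is
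$$C^*\big(\gaaa,K_\infty;C^\infty(Q(\Q)\backslash G(\A))^K\otimes E\big)\ .$$

Second, put $C^\infty_Q:=C^\infty(N_Q(\A)M_Q(\Q)\backslash G(\A))$. By van Est's theorem \cite{vE}, the inclusion of the forms invariant under $N_Q(\A)$ is a quasi-isomorphism. Averaging over $N_Q(\Q)\backslash N_Q(\A)$ is a left inverse of this inclusion, so it is a quasi-isomorphism onto $C^*(\gaaa,K_\infty;(C^\infty_Q)^K\otimes E)$. Averaging turns the pull-back along the covering for $Q'\subset Q$ into the constant term map $C^\infty_Q\to C^\infty_{Q'}$.

Third, we claim that the inclusion $\cA_Q\subset C^\infty_Q$ induces a quasi-isomorphism. The two spaces are parabolically induced from the automorphic forms and from the smooth functions on $M_Q(\Q)\backslash M_Q(\A)$, respectively. Let $U$ be either of these two modules. We have $G(\R)=Q(\R)K_\infty$. By Shapiro's lemma (\cite{BW}, III.2.5), the cohomology to be computed is induced from $Q(\A_f)$ to $G(\A_f)$ from
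$$H^*(\qaaa,K_\infty\cap M_Q(\R);U\otimes E)\ .$$
The Hochschild--Serre spectral sequence for $\naaa_Q\subset\qaaa$ has the second term
$$H^a\big(\qaaa/\naaa_Q,K_\infty\cap M_Q(\R);U\otimes H^b(\naaa_Q,E)\big)\ .$$
Now $H^b(\naaa_Q,E)$ is a finite-dimensional algebraic representation of $M_Q$. By (D) for the group $M_Q$, the inclusion induces an isomorphism of the second terms. This proves the claim.

The three steps turn the double complexes into $C^*(\gaaa,K_\infty;(\cB_\partial^\bullet)^K\otimes E)$ and $C^*(\gaaa,K_\infty;(\cB^\bullet)^K\otimes E)$. The single term $Q=G$ gives the assertions about $Y$. All maps commute with change of level and with right translation by $G(\A_f)$. In the limit over $K$ they are maps of smooth representations, and so they commute with $\T$.
\hB

We can now prove Theorem \ref{main}. We may assume that $E$ is irreducible. The infinitesimal character of $\tilde E$ is a dominant weight plus the half sum of the positive roots, and hence it is regular. Theorem \ref{gen} applies with $V=\tilde E$ and $C_\Lambda=\C$ to the complexes $\cA$, $\cB^\bullet$ and $\cB_\partial^\bullet$. Together with Proposition \ref{model} it gives both assertions.
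\hB

\section{Applications}\label{appl}

We first prove Corollary \ref{md}. The algebra in question is a finite-dimensional commutative $\Q$-algebra. By Theorem \ref{main} it has no nilpotent elements, so it is a product of number fields. Every surjection of modules over such an algebra splits. This yields the section.

For trivial coefficients, the Hecke operators generate a ring $R$ of endomorphisms of $H^*(Y,\Z)/{\rm torsion}$, and $R$ is an order in a product of number fields. Suppose that $\ell$ divides neither the discriminant of $R$ nor the order of the torsion subgroup of $H^*(Y,\Z)$. Then $H^*(Y,\F_\ell)=H^*(Y,\Z)\otimes\F_\ell$ is a module over $R/\ell R$, which is a product of fields.
\hB

Next let $G$ belong to a Shimura datum. As in \cite{Su}, assume that the maximal $\Q$-split central torus is also maximal $\R$-split in the center. Let $P_h\subset G_\C$ be the parabolic subgroup of a point $h$ of the domain, and let $\paaa_h$ be its Lie algebra. Choose $K_\infty$ such that the stabilizer of $h$ is $K_h=K_\infty A_G$. An irreducible representation $\tau$ of $P_h$ defines an automorphic vector bundle. Let $\mathcal V_\tau$ be its canonical extension to a smooth toroidal compactification $Y^{\rm tor}$. The generalized Verma module
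$$V_\tau:=\cU(\gaaa)\otimes_{\cU(\paaa_h)}\tilde\tau$$
is a finitely generated $\gK$-module with an infinitesimal character $\Lambda$.

\begin{kor}
The Jordan blocks of any element of $\T$ on $H^i(Y^{\rm tor},\mathcal V_\tau)$ have size at most $d(\Lambda)+1$. If $\Lambda$ is regular, then this space has a basis of simultaneous eigenvectors of $\T$.
\end{kor}
\proof
The main theorem of Su \cite{Su} is a Hecke-equivariant isomorphism
$$H^i(Y^{\rm tor},\mathcal V_\tau)\cong H^i(\paaa_h,K_h;\cA^K\otimes\tau)\ .$$
By the Poincar\'e lemma for exponential polynomials on $A_G$, we may replace $K_h$ by $K_\infty$ on the right. By Shapiro's lemma the right-hand side then equals $\Ext^i_{\gK}(V_\tau,\cA)^K$. Now apply Theorem \ref{gen}.
\hB

Finally we return to the situation of \cite{BO}. Let $G$ be simply connected, and let $G(\R)$ be almost simple of real rank one. By strong approximation, $Y=\Gamma\backslash X$ with $\Gamma=G(\Q)\cap K$. Let $V$ be a Harish-Chandra module with infinitesimal character $\Lambda$, and let $V_{-\infty}$ be its distribution globalization.

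\begin{kor}\label{rk1}
The Jordan blocks of the Hecke operators at the hyperspecial primes on $H^i(\Gamma,V_{-\infty})$ have size at most $d(\Lambda)+1$.
\end{kor}
\proof
Let $\cS$ be the space of $K_\infty$-finite functions on $\Gamma\backslash G(\R)$ all of whose derivatives have moderate growth. By \cite{BO}, Prop.~4.5 and Thm.~6.1, the groups $H^i(\Gamma,V_{-\infty})$ are computed by the $\Gamma$-invariants of a standard resolution. That resolution is a complex of invariant differential operators. Its invariants therefore have the form $\Hom_{\gK}(F_\bullet,\cS)$, where $F_\bullet$ is a complex of finitely generated projective modules. The complex $F_\bullet$ resolves the dual module $\tilde V$, because the standard resolution is also exact on formal power series (\cite{BO}, Prop.~4.1 and the proof of Lemma 2.6). Thus
$$H^i(\Gamma,V_{-\infty})\cong\Ext^i_{\gK}(\tilde V,\cS)\ .$$

Let $\mu$ be the eigenvalue of the Casimir operator $\Omega$ on $\tilde V$. Its generalized $\mu$-eigenspaces in $\cS$ and in $\cA^K$ coincide; call this space $\cS_\mu$. By \cite{BO}, Thm.~7.1 and its proof, the cokernel of $\Omega-\mu$ on $\cS$ is represented by cusp forms in $\cS_\mu$. Hence $\Omega-\mu$ is bijective on $\cS/\cS_\mu$, and it is also bijective on $\cA^K/\cS_\mu$. By Wigner's lemma we may replace $\cS$ by $\cA^K$. These identifications commute with the Hecke correspondences, and the infinitesimal character of $\tilde V$ is $-\Lambda$. The corollary now follows from Theorem \ref{gen}.
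\hB

\section{The groups $GL(n)$}\label{gln}

In this section we prove the last assertion of Theorem \ref{ext}. Let $G=GL(n)$ and $K_\infty=O(n)$. Let $\Lambda\in\C^n$, ordered such that ${\rm Re}\,\Lambda_1\ge\dots\ge{\rm Re}\,\Lambda_n$. Then $d:=d(\Lambda)$ is the number of pairs $i<j$ with $\Lambda_i=\Lambda_j$. We take
$$V:=\cU(\gaaa)/(\cU(\gaaa)\kaaa+\cU(\gaaa)\maaa)\ ,$$
where $\kaaa$ is the complexified Lie algebra of $K_\infty$. Then $\Hom_{\gK}(V,\cA)$ is the space of $K_\infty$-invariant automorphic forms which are annihilated by $\maaa$.

Fix a prime $\ell\ge2n+1$, and let $p$ be a prime which is a primitive root modulo $\ell$. Let $T_p$ be the Hecke operator of ${\rm diag}(p,1,\dots,1)$.

\begin{prop}\label{sharp}
On the forms in $\Hom_{\gK}(V,\cA)$ which are unramified outside $\ell$, the operator $T_p$ has a Jordan block of size $d+1$.
\end{prop}

\proof
Choose $n$ distinct even Dirichlet characters modulo $\ell$, and let $\chi_1,\dots,\chi_n$ be the associated Hecke characters. They are trivial on $\R^*$ and unramified outside $\ell$. For $i\ne j$ the quotient $\chi_i/\chi_j$ is ramified at $\ell$, and $\chi_i(p)\ne\chi_j(p)$.

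Let $P$ be the Borel subgroup, let $\pi:=\bigotimes_i\chi_i|\cdot|^{\Lambda_i}$, and let $\xi$ be the class of $(P,\pi)$. The characters $w\pi$, $w\in W$, are pairwise distinct. Thus $\cO_\xi=\cO_M$. Take a non-zero $\phi\in I(\pi)$ which is spherical at all places except $\ell$.

We claim that all $C(w,\lambda)\phi$ are holomorphic at $\lambda=0$. Put $s_{ij}:=\Lambda_i-\Lambda_j+\lambda_i-\lambda_j$. By the Gindikin--Karpelevich formula, the places other than $\ell$ contribute the factor
$$\prod_{i<j,\ w(i)>w(j)}\frac{L(s_{ij},\chi_i/\chi_j)}{L(1+s_{ij},\chi_i/\chi_j)}\ ,$$
where the $L$-functions include their gamma factors. The numerators are entire. The denominators do not vanish at $\lambda=0$, since there ${\rm Re}\,s_{ij}\ge0$. The local operator at $\ell$ is a composition of rank one operators. These have no poles because $\chi_i/\chi_j$ is ramified. This proves the claim.

Let $D\in\cD_M$, and choose $q$ as in (B). Write $D=qD'$ and put $f_D:=D'(q\,\cE^G(\phi,\cdot))$. By (\ref{ct}) and the claim,
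$$\kappa_G(f_D)=\sum_{w\in W}D\big((C(w,\lambda)\phi)_{w\lambda}\big)\ .$$
Hence $f_D$ depends only on $D$. By (\ref{act}) the map $D\mapsto f_D$ is $\cO_M$-linear. It is injective, since the component of $\kappa_G(f_D)$ in $J(\pi)$ is $D(\phi_\lambda)$.

Identify $D$ with the polynomial $h(x)=D(e^{\langle\lambda,x\rangle})$. Then $a\in\cO_M$ acts as $a(\partial_x)$. We choose
$$h(x):=\prod_{i<j,\ \Lambda_i=\Lambda_j}(x_i-x_j)\ .$$
For $z\in\maaa$ the polynomial $\epsilon_\pi(z)$ is $W_\Lambda$-invariant and has no constant term. Therefore $\epsilon_\pi(z)(\partial_x)h$ is $W_\Lambda$-alternating of degree less than $d$, and so it vanishes. It follows that $f_h\in\Hom_{\gK}(V,\cA)$.

On the other hand,
$$\epsilon_\pi(T_p)(\lambda)=p^{(n-1)/2}\sum_i\chi_i(p)\,p^{-\Lambda_i-\lambda_i}=t+\sum_ib_i\lambda_i+O(|\lambda|^2)\ ,$$
where $t$ is a constant and $b_i=-p^{(n-1)/2-\Lambda_i}\chi_i(p)\log p$. If $i\neq j$ and $\Lambda_i=\Lambda_j$, then $b_i\ne b_j$. Since $h$ is homogeneous of degree $d$, we obtain
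$$(T_p-t)^df_h=d!\,h(b)\,f_1\neq0\ ,\qquad(T_p-t)^{d+1}f_h=0\ .$$
This proves the proposition and completes the proof of Theorem \ref{ext}.
\hB

For $n=2$ and $\Lambda=0$, the form $f_h$ is the first derivative of an Eisenstein series at the center of the unitary axis. It is a true eigenfunction of the Laplacian with eigenvalue $1/4$, but it is not a sum of Hecke eigenforms. In the notation of \cite{BO}, Prop.~9.1, it gives a Jordan block of size two in $H^0(\Gamma,H^\lambda_{-\infty})$ at $\lambda=0$. For Fuchsian groups this is the only parameter at which the infinitesimal character is singular.

\end{document}
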